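\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\title{Positive scalar curvature and $K$-theory for arbitrary fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IE}{\mathbb E}
\newcommand{\IB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bc}{\mathbf c}
\newcommand{\EG}{\underline{E}G}
\newcommand{\KA}{K^{\cA}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cl}{Cl}
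\DeclareMathOperator{\Ex}{\mathbf E}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{gtheorem}{General Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\begin{document}

\begin{abstract}
We prove that a closed spin manifold of positive scalar curvature represents
zero in the equivariant $KO$-homology of the classifying space for proper
actions of its fundamental group. No hypothesis on the group is needed. For all
torsion free groups this solves the stable existence problem for such metrics.
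\end{abstract}

\maketitle

\section*{Introduction}

The Dirac operator of a closed spin manifold $M$ with fundamental group $G$
defines a class $[M]$ in $KO_n^G(\EG)$, the source of the real Baum-Connes
assembly map. Since the work of Gromov-Lawson~\cite{GL} and Rosenberg~\cite{R}
this class has been expected to obstruct positive scalar curvature. Let $\IB$ be
a Bott manifold, i.e., a simply connected closed spin $8$-manifold with
$\widehat A(\IB)=1$.

\begin{mtheorem}
Let $M$ be a closed connected spin manifold of dimension $n$ with fundamental
group $G$.
\begin{enumerate}[(i)]
\item If $M$ has a metric of positive scalar curvature, then $[M]=0$ in
$KO_n^G(\EG)$.
\item Suppose that $G$ is torsion free. Then $M\times\IB^k$ has a metric of
positive scalar curvature for some $k\ge0$ if and only if $[M]=0$ in $KO_n(BG)$.
\end{enumerate}
\end{mtheorem}

The General Theorem below extends (i) to proper actions and weakens the
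curvature hypothesis to a spectral one.

Rosenberg showed that positive scalar curvature kills the image of $[M]$ in the
$K$-theory of the group $C^*$-algebra. This gives (i) whenever the assembly map
is injective, for instance for linear groups~\cite{GHW}. For arbitrary groups
Hanke-Schick~\cite{HS} treat the rational part of $[M]$ detected by products of
cohomology classes of degree at most two. The reduced $C^*$-algebra cannot yield
the general statement: the preprint~\cite{O1} constructs a torsion free group
whose reduced assembly map is not rationally injective. For the maximal
$C^*$-algebra injectivity is, as far as we know, open. The factors $\IB$ cannot
be omitted from (ii), see~\cite{DSS}.

Our starting point is the proof of the Farrell-Jones Conjecture for $GL_n(\IZ)$
by Bartels, L\"uck, Reich and R\"uping~\cite{BLRR}. It transfers $K$-theory
classes along homotopy actions, and gains control from the flow space of a
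symmetric space. We keep the transfer, but obtain control from a construction
that exists for every group. The question recalled in~\cite{BLRR}, whether
$GL_n(\IZ)$ satisfies the Baum-Connes Conjecture, is not answered here.

\subsection*{The formulation of the obstruction}

\begin{definition}\label{def:class}
Let a countable group $G$ act properly, cocompactly and isometrically on a
connected Riemannian spin manifold $X$ of dimension $n$, and let a lift of the
action to the spin structure be given. The Dirac operator defines an element of
$KKO_n^G(C_0(X),\IR)$. We denote by $[X]$ its image in
\[
KO_n^G(\EG)=\operatorname{colim}_Y KKO_n^G(C_0(Y),\IR),
\]
where $Y$ runs over the cocompact subspaces of the classifying space $\EG$ for
proper actions. For a closed spin manifold $M$ we put $[M]:=[\widetilde M]$.
\end{definition}

If $G$ is torsion free, this group is $KO_n(BG)$, and $[M]$ is the image of the
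$KO$-fundamental class under the classifying map.

\begin{remark}[Groups with torsion]
Stolz~\cite{St} shows for an arbitrary group $G$ that $[M]=0$ in $KO_n^G(\EG)$
implies positive scalar curvature on some $M\times\IB^k$. Together with (i) this
removes the hypothesis on $G$ from (ii). Only an outline of his argument is in
print, so we do not include this case in the Main Theorem.
\end{remark}

Rationally no stabilization is needed. The \emph{higher $\widehat A$-genera} of
$f\colon M\to BG$ are the numbers
$\langle\widehat A(M)\cup f^*x,[M]\rangle$ for $x\in H^*(BG;\IQ)$, where $[M]$
here denotes the homological fundamental class.

\begin{corollary}\label{cor:rational}
Let $G$ be any group. A class in $\Omega_n^{\mathrm{spin}}(BG)$ has a non-zero
multiple represented by a manifold of positive scalar curvature if and only if
all its higher $\widehat A$-genera vanish.
\end{corollary}

\subsection*{Extension to proper actions and spectral bounds}

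Let $\Delta\ge0$ be the Laplacian on functions.

\begin{gtheorem}
Let $G$ and $X$ be as in Definition~\ref{def:class}. If the spectrum of
$\Delta+\scal/4$ on $L^2(X)$ is contained in $(0,\infty)$, then $[X]=0$ in
$KO_n^G(\EG)$.
\end{gtheorem}

\begin{corollary}\label{cor:aspherical}
Let $M$ be a closed aspherical Riemannian manifold, spin or not. Then the
spectrum of $\Delta+\scal/4$ on $L^2(\widetilde M)$ meets $(-\infty,0]$. In
particular $M$ does not have positive scalar curvature.
\end{corollary}

The last assertion was conjectured by Gromov and Lawson. It concerns only the
top-dimensional part of $[M]$ and can also be approached by minimal
hypersurfaces, see~\cite{CL} for dimensions at most five. Our emphasis is on the
whole class $[M]$, including its lower-dimensional and torsion parts.

\subsection*{Discussion of the proof}

Positive scalar curvature gives more than a spectral gap. By Kato's inequality
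the heat kernel of the Dirac operator decays in absolute value. So the index
vanishes over a completion $\cA$ of the group ring whose norm depends only on
the absolute values of the coefficients. This is shown in
Section~\ref{sec:Dirac}.

It remains to prove that the real assembly map for $\cA$ is injective. Such
\emph{unconditional} completions were introduced by Lafforgue~\cite{L}.
Isomorphism statements for them go under the name of Bost's conjecture, and
in~\cite{L} they are proved under geometric hypotheses. We need one for an
arbitrary group. A precedent for a statement about $\ell^1(G)$ valid for all
groups is~\cite{O2}, which we do not use.

In Section~\ref{sec:paths} we construct a homotopy action on a space of recent
histories of a walk in $G$. To a history we assign a probability measure on $G$,
in a manner modelled on the spherical embedding of
Besson-Courtois-Gallot~\cite{BCG}. This assignment is almost equivariant. But
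there is no bound on dimensions, so we also need a derivative of small
\emph{trace norm}, and the construction only makes this norm bounded.

Section~\ref{sec:trace} gains the missing factor. We sample from the measure and
replace it by a Bayesian prediction of the next sample. Histories of length $m$
have entropy $O(m)$, and averaging over the sample sizes between $m$ and $m^2$
gains a factor $\sqrt{\log m}$. The entropy inequality used here is taken from
Yang-Barron~\cite{YB}.

In Section~\ref{sec:transfer} these data are turned into operators on
differential forms. In Section~\ref{sec:K} we combine the resulting transfer with
the Bott periodicity theorem of Higson-Kasparov-Trout~\cite{HKT}.
Section~\ref{sec:proofs} contains the proofs of the results stated above.

\section{The space of paths and the Gibbs map}\label{sec:paths}

In Sections~\ref{sec:paths} to~\ref{sec:transfer} the group $G$ is generated by a
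finite symmetric set $S$ containing $e$. We write $|y|$ for the word length and
$\ell^2$ for $\ell^2(G;\IR)$. Let $m\ge4$ be an integer. The letter $C_0$ denotes
absolute constants, while $C$ and the constants in $O(\cdot)$ may depend on
$|S|$. None of them depends on $m$, and they may change from line to line.

\subsection{The space of paths}

Let $\IE$ be the space of sequences $x=(x_1,\dots,x_{2m^2})$, where
$x_j\in\ell^2$ is supported in the ball of radius $\lceil j/m\rceil$. It is a
Euclidean space with $|x|^2=m^{-1}\sum_j\|x_j\|^2$. One should think of $x_j$ as
the position of a walker $j/m$ steps ago, seen from the present position. We put
$x_j=\delta_e$ for $j\le0$.

The linear part of an affine map $\psi$ is denoted by $\psi'$. The shift
$(\sigma x)_j=x_{j-1}$ is affine and fixes $o=(\delta_e,\dots,\delta_e)$. Its
linear part is a contraction with $(\sigma')^{2m^2}=0$.

Fix once and for all a smooth $\varphi\colon\IR\to[0,1]$ which is $0$ on
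$(-\infty,1/4]$ and $1$ on $[3/4,\infty)$. For $g\in S$ define an affine map
$\psi_g\colon\IE\to\IE$ by
\[
(\psi_gx)_j=
\begin{cases}
\varphi(j/m)\,\delta_{g^{-1}}+(1-\varphi(j/m))\,\delta_e & j\le m,\\
g^{-1}x_{j-m} & j>m.
\end{cases}
\]
For $g,h\in S$ with $k=gh\in S$ let $\psi^t_{g,h}$ be the piecewise linear path
of affine maps with vertices
\[
\psi_h\psi_g,\quad\sigma^m\psi_k,\quad\sigma^{m-1}\psi_k,\quad\dots,\quad\psi_k.
\]
Let $\cM_k$ be the set of all maps on these paths with $gh=k$, and put
$\cM=\bigcup_k\cM_k$. For $\psi\in\cM_k$ there are $i\in\IZ$ and $t\in[0,1]$ with
\begin{equation}\label{eq:linear}
\psi'=k^{-1}(\sigma')^i\bigl((1-t)+t\sigma'\bigr),\qquad m\le i\le i+t\le2m.
\end{equation}
The entries of $\psi(0)$ are non-negative, are supported in $S$, and vanish for
$j>2m$.

A composite of $2m$ maps from $\cM$ is constant. Let $Z\subset\IE$ be the set of
values of such composites. It is compact and invariant under $\cM$.

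\begin{lemma}\label{lem:Z}
Let $x\in Z$.
\begin{enumerate}[(i)]
\item Each $x_j$ is a probability vector, $\|x_j-x_{j-1}\|\le C_0/m$, and
$\|x_j-2x_{j-1}+x_{j-2}\|\le C_0/m^2$.
\item If $a\in\supp x_i$ and $b\in\supp x_j$ with $i,j\ge0$, then
$|a^{-1}b|\le10+|i-j|/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) These conditions are convex, hold for $o$, and are preserved by $\sigma$.
They are also preserved by $\psi_g$, because the first formula for
$(\psi_gx)_j$ is valid for all $j\le m$ and the second for all $j\ge m-1$.

(ii) Write $x$ as the value of $\psi_1\cdots\psi_{2m}$ with $\psi_r\in\cM_{k_r}$,
so that $x=\sum_r\psi_1'\cdots\psi'_{r-1}\psi_r(0)$. Let $\tau_r\in[m,2m]$ be the
number $i+t$ in~\eqref{eq:linear} for $\psi_r$. Put
$t_r=\tau_1+\dots+\tau_{r-1}$ and $a_r=k_1^{-1}\cdots k_{r-1}^{-1}$. The entries
of the $r$-th summand are supported in $a_rS$ and vanish unless
$|j-t_r|\le4m$. The same is true of $x_0$ with $r=1$. The claim follows since
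$|a_r^{-1}a_{r'}|\le|r-r'|\le|t_r-t_{r'}|/m$.
\end{proof}

We shorten the direction in which time passes. Put $V(x)=m(\sigma x-x)$, and
equip $\IE$ with the Riemannian metric whose norm on covectors at $x$ is
\[
|\alpha|_x^2=|\alpha|^2+\alpha(V(x))^2.
\]
A tangent vector $w$ then satisfies $|w|_x\le|w|$, and $|V(x)|_x\le1$.

\begin{lemma}\label{lem:metric}
With respect to this metric the following holds.
\begin{enumerate}[(i)]
\item For $\psi\in\cM$ and $x\in\IE$ the map
$\psi^*\colon\bigwedge T^*_{\psi x}\IE\to\bigwedge T_x^*\IE$ of full exterior
algebras has norm at most $C_0$.
\item For $x\in Z$ the path $t\mapsto\psi^t_{g,h}(x)$ has length at most $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\psi'$ commutes with $\sigma'$, we have $\psi'V(x)=V(\psi x)+w$ with
$w=-V(\psi o)$. The entries of $w$ have norm at most $C_0$ and vanish for $j>2m$.
Hence $|w|\le C_0$.

Embed $T_x^*\IE$ isometrically in $\IE^*\oplus\IR$ by
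$\alpha\mapsto(\alpha,\alpha(V(x)))$. On covectors $\psi^*$ is then a restriction
of $(\alpha,\tau)\mapsto(\alpha\circ\psi',\tau+\alpha(w))$. This is the sum of a
contraction $P$ and a rank one map $\langle b,\cdot\rangle a$ of norm $|w|$. Its
$r$-th exterior power is
$\bigwedge^rP+(a\wedge\cdot)\circ\bigwedge^{r-1}P\circ\iota_b$, which has norm at
most $1+|w|$.

(ii) The first segment is a translation by a vector with at most $2m$ non-zero
entries, each of norm at most $2$. Each of the other $m$ segments has the form
$y_t=y+tV(y)/m$ with $y\in Z$ and $t\in[0,1]$. The entries of
$V(y_t)-V(y)=t(\sigma'-1)V(y)$ have norm at most $C_0/m$ by
Lemma~\ref{lem:Z}~(i). So $|V(y)|_{y_t}\le C_0$, and the segment has length at
most $C_0/m$.
\end{proof}

\subsection{The Gibbs map}

Put $\lambda=2\log(2|S|)$, so that $\sum_ye^{-\lambda|y|/2}\le2$. For a finitely
supported $u\ne0$ in $\ell^2$ and $y\in G$ let
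\[
f_y(u)=\|u\|^{-2}\sum_au(a)^2\,|y^{-1}a|.
\]
For a sequence $x$ with non-zero entries and $0\le s\le m^2$ define
\[
E_s(x,y)=\frac{\lambda}{m^2}\sum_{j=s+1}^{s+m^2}f_y(x_j),\qquad
\nu_s(x)(y)=\frac{e^{-E_s(x,y)}}{\sum_ze^{-E_s(x,z)}},\qquad
\nu(x)=\frac1{m^2}\sum_{s=1}^{m^2}\nu_s(x).
\]
As $y$ varies, the function $a\mapsto|y^{-1}a|-|y|$ has only finitely many
restrictions to a given ball. Therefore $\nu$ is a smooth map from a neighborhood
of $Z$ to a finite dimensional subspace of $\ell^1(G)$.

We write $\Ent(p)=-\sum p\log p$ and $\KL(p\|q)=\sum p\log(p/q)$ for probability
measures $p,q$ on $G$.

\begin{proposition}\label{prop:Gibbs}
There is a set $\cW$ of at most $e^{Cm}$ strictly positive probability measures
on $G$ such that for all $x\in Z$ the following holds.
\begin{enumerate}[(i)]
\item $\sum_y\nu(x)(y)\,|d\log\nu(\cdot)(y)|_x^2\le C/m$.
\item $\|k\,\nu(\psi x)-\nu(x)\|_1\le C/m$ for $\psi\in\cM_k$.
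\item $\Ent(\nu(x))\le Cm$, and $\KL(\nu(x)\|w)\le C/m$ for some $w\in\cW$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Z} every point $u$ on the segment from $x_j$ to $x_{j-1}$ is a
probability vector supported in a set of diameter at most $11$. So
$\|u\|\ge1/C$. The gradient of $f_y$ at $u$ is
$a\mapsto2u(a)(|y^{-1}a|-f_y(u))/\|u\|^2$ and has norm at most $C$. The second
derivative of $f_y$ along the segment is at most $C\|x_j-x_{j-1}\|^2$. All these
bounds are uniform in $y$.

(i) In the flat metric we get $|dE_s(\cdot,y)|^2\le m\cdot m^2\cdot Cm^{-4}=C/m$.
A bound of the same form follows for $d\log\nu_s(y)$, and then for the convex
combination $d\log\nu(y)$.

Next we differentiate along $V$. Put
$\delta_s=E_{s-1}-E_s=\lambda m^{-2}(f_y(x_s)-f_y(x_{s+m^2}))$. This is $O(1/m)$
by Lemma~\ref{lem:Z}~(ii). Taylor's formula gives $dE_s(V)=m\delta_s+O(1/m)$.
Writing $\langle\cdot\rangle$ for the mean with respect to $\nu_s$, we have
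$\nu_{s-1}=\nu_se^{-\delta_s}/\langle e^{-\delta_s}\rangle$ and
$d\nu_s(V)=-\nu_s\,(dE_s(V)-\langle dE_s(V)\rangle)$. Hence, pointwise on $G$,
\[
d\nu_s(V)=m(\nu_{s-1}-\nu_s)+O(1/m)\,\nu_s,\qquad
d\nu(V)=\tfrac1m(\nu_0-\nu_{m^2})+O(1/m)\,\nu.
\]
Since $\nu_{s-1}=e^{O(1/m)}\nu_s$, we have $\nu_0+\nu_{m^2}\le Cm\,\nu$.
Therefore $\sum_y(d\nu(V)(y))^2/\nu(y)\le C/m$.

(ii) Let $i,t$ be as in~\eqref{eq:linear}. For $j>2m$ we have
$k(\psi x)_j=(1-t)x_{j-i}+tx_{j-i-1}$. For $s\ge2m$ it follows that
$E_s(\psi x,k^{-1}y)=E_{s-i}(x,y)+O(1/m)$, and so
$k\nu_s(\psi x)=e^{O(1/m)}\nu_{s-i}(x)$. The $O(m)$ remaining values of $s$
contribute $O(1/m)$.

(iii) We have $E_s(x,y)=\lambda|y|+O(m)$, hence
$\nu(y)=e^{-\lambda|y|+O(m)}$. By Jensen's inequality
$\frac\lambda2\sum\nu(y)|y|\le\log\sum\nu(y)e^{\lambda|y|/2}\le Cm$. This gives
the bound on the entropy.

Consider sequences $a=(a_1,\dots,a_{2m})$ in $G$ with $|a_1|\le12$ and
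$|a_i^{-1}a_{i+1}|\le12$. Put $x^a_j=\delta_{a_{\lceil j/m\rceil}}$, and let
$\cW$ consist of the measures $\nu(x^a)$.

Given $x\in Z$, choose the $a_i$ independently at random, $a_i$ having the law
$m^{-1}\sum_{\lceil j/m\rceil=i}x_j^2/\|x_j\|^2$. By Lemma~\ref{lem:Z}~(ii) the
resulting sequence is of the above type. Put $\eta_s(y)=E_s(x^a,y)-E_s(x,y)$.
Each block $\{j\mid\lceil j/m\rceil=i\}$ contained in $\{s+1,\dots,s+m^2\}$
contributes an independent centered summand of size $O(1/m)$. The at most two
incomplete blocks contribute $O(1/m)$. So $|\eta_s(y)|\le C$ and
$\Ex\eta_s(y)^2\le C/m$ for every $y$. Moreover
\[
\KL(\nu_s(x)\|\nu_s(x^a))=\langle\eta_s\rangle+\log\langle e^{-\eta_s}\rangle
\le\langle\eta_s+e^{-\eta_s}-1\rangle\le C\langle\eta_s^2\rangle.
\]
Since $\KL$ is jointly convex, $\Ex\KL(\nu(x)\|\nu(x^a))\le C/m$. Some $a$
achieves this bound.
\end{proof}

\section{Lowering the trace norm of the derivative}\label{sec:trace}

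The trace norm $\|A\|_{\tr}$ of a linear map $A\colon T_x\IE\to\ell^2$ is the
infimum of $\sum_i|\alpha_i|_x\|v_i\|$ over all representations
$A=\sum_i\alpha_i\otimes v_i$.

\begin{proposition}\label{prop:xi}
For large $m$ there is a smooth map $\xi$ from a neighborhood of $Z$ to the unit
sphere of a finite dimensional subspace of $\ell^2$ such that for $x\in Z$ and
$\psi\in\cM_k$
\[
\|d\xi_x\|_{\tr}\le\frac{C}{\sqrt{\log m}},\qquad
\|k\,\xi(\psi x)-\xi(x)\|\le\frac{C}{\sqrt{\log m}}.
\]
\end{proposition}

\begin{proof}
For $r\ge1$ and $y_1,\dots,y_r\in G$ put
\[
Q(y_1,\dots,y_r)=\frac1{|\cW|}\sum_{w\in\cW}\sum_{g\in G}\prod_{i=1}^rw(g^{-1}y_i).
\]
Then $Q(y_1)=1$ and $\sum_zQ(y_1,\dots,y_r,z)=Q(y_1,\dots,y_r)$. Thus
\[
q_{y_1,\dots,y_r}(z)=Q(y_1,\dots,y_r,z)/Q(y_1,\dots,y_r)
\]
is a probability measure. Define a polynomial map $\ell^1(G)\to\ell^2$ by
\[
\Phi_r(p)=\sum_{y_1,\dots,y_r}p(y_1)\cdots p(y_r)\,\sqrt{q_{y_1,\dots,y_r}}.
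\]
We will use the average
\[
\Phi=\frac1J\sum_{r=m}^{m^2}\frac{\Phi_r}{r},\qquad
J=\sum_{r=m}^{m^2}\frac1r\ge\log m.
\]
The map $\Phi\circ\nu$ is smooth with finite dimensional range.

Fix $x\in Z$. Write $\nu=\nu(x)$ and choose $w$ as in
Proposition~\ref{prop:Gibbs}~(iii). Let $y_1,y_2,\dots$ be independent with law
$\nu$. Put $q_r=q_{y_1,\dots,y_r}$ and $\rho_r=\Ex\|\sqrt{q_r}-\sqrt\nu\|^2$.
Recall the inequality $\|\sqrt q-\sqrt p\|^2\le\KL(p\|q)$. We also have
\[
|\cW|^{-1}w(y_1)\cdots w(y_r)\le Q(y_1,\dots,y_r)\le1,
\]
so the logarithms below are integrable. Telescoping gives
\begin{equation}\label{eq:risk}
\begin{split}
\sum_{r=1}^{m^2}\rho_r
&\le\sum_{r=1}^{m^2}\Ex\log\frac{\nu(y_{r+1})}{q_r(y_{r+1})}
=\Ex\log\frac{\nu(y_2)\cdots\nu(y_{m^2+1})}{Q(y_1,\dots,y_{m^2+1})}\\
&\le\log|\cW|+(m^2+1)\KL(\nu\|w)+\Ent(\nu)\le Cm.
\end{split}
\end{equation}
By convexity
\begin{equation}\label{eq:close}
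\|\Phi(\nu)-\sqrt\nu\|^2\le\frac1J\sum_{r=m}^{m^2}\frac{\rho_r}r\le\frac CJ.
\end{equation}

The random covector $s_r=\sum_{i=1}^rd\log\nu(\cdot)(y_i)$ is a sum of
independent centered terms. So $\Ex|s_r|_x^2\le Cr/m$ by
Proposition~\ref{prop:Gibbs}~(i). Differentiating the definition of $\Phi_r$ and
using $\Ex s_r=0$ we find
\[
d(\Phi_r\circ\nu)_x=\Ex\bigl[s_r\otimes\sqrt{q_r}\bigr]
=\Ex\bigl[s_r\otimes(\sqrt{q_r}-\sqrt\nu)\bigr].
\]
This is an average of rank one maps, and its trace norm is at most
$\sqrt{Cr\rho_r/m}$. The Cauchy-Schwarz inequality and~\eqref{eq:risk} yield
\[
\|d(\Phi\circ\nu)_x\|_{\tr}\le\frac C{J\sqrt m}\sum_{r=m}^{m^2}\sqrt{\frac{\rho_r}r}
\le\frac C{J\sqrt m}\,\sqrt{m}\,\sqrt J=\frac C{\sqrt J}.
\]

For large $m$ we have $\|\Phi\circ\nu\|\ge1/2$ on $Z$ by~\eqref{eq:close}. Put
$\xi=(\Phi\circ\nu)/\|\Phi\circ\nu\|$. The first estimate follows. The second
follows from~\eqref{eq:close} at $x$ and at $\psi x$, from
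Proposition~\ref{prop:Gibbs}~(ii), and from
$\|\sqrt p-\sqrt q\|^2\le\|p-q\|_1$.
\end{proof}

\section{The transfer}\label{sec:transfer}

Let $\Cl$ be the complex Clifford $C^*$-algebra of $\ell^2$. It is generated by
self-adjoint elements $\cl(v)$, linear in $v\in\ell^2$, with
$\cl(v)^2=\|v\|^2$. The group acts by $g(\cl(v))=\cl(gv)$. An operator on a
Banach space is \emph{approximable} if it is a norm limit of operators of finite
rank. The symbol $\check\otimes$ denotes the injective tensor product.

\begin{proposition}\label{prop:transfer}
There is an absolute constant $C_1$ with the following property. For every $G$,
$S$ and $\varepsilon>0$ there is a complex Banach space $\cE$ with an isometric
grading involution $\gamma$ and the following bounded operators.
\begin{enumerate}[(i)]
\item An odd operator $d$ with $d^2=0$ and $\|d\|\le1$, and a rank one idempotent
$\Pi$ with $\gamma\Pi=\Pi\gamma=\Pi$ and $d\Pi=\Pi d=0$.
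\item Even approximable operators $T_g$ for $g\in S$, and odd approximable
operators $H_{g,h}$ for $g,h,gh\in S$, all of norm at most $C_1$, such that
$dT_g=T_gd$ and $T_gT_h-T_{gh}=dH_{g,h}+H_{g,h}d$.
\item Odd approximable operators $K_g$ with $T_g-\Pi=dK_g+K_gd$.
\item A finite sum $\bc=\sum_i\xi_i\otimes\cl(v_i)$, with $\xi_i$ even, such that
$\bc^2=1$ and the operators
\[
d\bc-\bc d,\qquad T_g\cdot g(\bc)-\bc T_g,\qquad H_{g,h}\cdot gh(\bc)-\bc H_{g,h}
\]
have norm at most $\varepsilon$ on $\cE\check\otimes A$ for every $C^*$-algebra
$A$ containing $\Cl$ unitally.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $m$ so that the bounds in Proposition~\ref{prop:xi} are less than a number
$\delta$ to be specified at the end. For the auxiliary norm
$\|z\|_*=\sum_j2^{-j}\|z_j\|$ each $\psi'$ with $\psi\in\cM$ has norm at most
$1/2$. Let $U$ be the open $8r$-neighborhood of $Z$ for this norm.

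A map $\psi+z$ with $\psi\in\cM$ and $\|z\|_*<2r$ sends $U$ into the
$6r$-neighborhood of $Z$. Since $Z$ and $\cM$ are compact, we can choose $r$ so
small that Lemma~\ref{lem:metric} and Proposition~\ref{prop:xi} hold on the
closure of $U$ for all these maps, with doubled constants. We also require that
a segment of $\|\cdot\|_*$-length $r$ has flat length at most $1$.

Let $\|\omega\|_\infty$ be the supremum of the pointwise norm of a form, taken
with respect to the metric $|\cdot|_x$. Let $\cE$ be the completion of the space
of smooth complex forms on $U$ for which
$\|\omega\|=\max(\|\omega\|_\infty,\|d\omega\|_\infty)$ is finite. It is graded
by parity. The norm on $\cE\check\otimes A$ is given by the same formula for
$A$-valued forms, where $\|\omega\|_\infty$ is the supremum of
$\|\omega_x(\Xi)\|_A$ over unit multivectors $\Xi$. For a homogeneous operator
$Y$ we have
\begin{equation}\label{eq:graph}
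\|Y\|\le\|Y\|_\infty+\|[d,Y]\|_\infty,
\end{equation}
where the commutator is graded and the norms on the right are operator norms for
$\|\cdot\|_\infty$.

Let $z$ and $\bar z$ be independent random vectors with the same smooth density,
supported in $\{\|z\|_*<r\}$. Put $T_g=\Ex(\psi_g+z)^*$. Then
\[
T_gT_h=\Ex(\psi_h\psi_g+\psi_h'\bar z+z)^*.
\]
Deform the map on the right by first shrinking $\psi_h'\bar z$ linearly to zero
and then following $\psi^t_{g,h}+z$. The expectation of the de Rham homotopy
operator of this deformation is, up to sign, the required $H_{g,h}$. The norm
bounds follow from Lemma~\ref{lem:metric} and~\eqref{eq:graph}.

Both $T_g$ and $H_{g,h}$ factor through convolution with the density of $z$,
regarded as an operator from $\cE$ to $C^1$-forms on the closed
$6r$-neighborhood of $Z$. This operator has a smooth kernel. Approximating the
kernel by polynomials shows that $T_g$ and $H_{g,h}$ are approximable. This
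proves (ii).

The operator $\Pi=T_e^{2m}$ is an average of pullbacks along constant maps. So it
satisfies (i), and $T_g\Pi=\Pi$. For (iii) take
$K_g=-\sum_{i=0}^{2m-1}H_{g,e}T_e^i$.

Let $\bc$ be multiplication by the function $\cl(\xi(x))$. If
$d\xi_x=\sum_i\alpha_i\otimes v_i$, then $d\bc-\bc d$ acts at $x$ as
$\sum_i\cl(v_i)\,\alpha_i\wedge\cdot$. Hence
$\|d\bc-\bc d\|_\infty\le2\delta$. This is where the trace norm is needed. The
same bound holds for the translates $k(\bc)$.

Let $Y$ be one of the operators $T_k$, $T_gT_h$ or $H_{g,h}$, where $k=gh$. The
value of $Y\omega$ at $x$ is an integral over values of $\omega$ at points
$x'=\psi x+z$ with $\psi\in\cM_k$ and $\|z\|_*<2r$. At these points
$\|k\xi(x')-\xi(x)\|\le2\delta$. So
$\|Y\cdot k(\bc)-\bc Y\|_\infty\le C_0\delta$.

Finally $[d,T_g]=0$ and $[d,H_{g,h}]=T_gT_h-T_{gh}$. By the Leibniz rule
and~\eqref{eq:graph}, the three operators in (iv) have norm at most $C_0\delta$.
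Take $\delta=\varepsilon/C_0$.
\end{proof}

\section{$K$-theory of an unconditional completion}\label{sec:K}

Now let $G$ be any countable group. Let $B$ be a real or complex Banach algebra
with an isometric $G$-action. For a finite sum $b=\sum_gb_gg$ in the algebraic
crossed product, let $\|b\|$ be the norm of convolution by the function
$g\mapsto\|b_g\|$ on $\ell^2$. This norm is submultiplicative, monotone in the
numbers $\|b_g\|$, and at most $\sum_g\|b_g\|$.

Let $\cA(G,B)$ be the completion. Truncations to finite subsets of $G$ are
contractive, so every element is the limit of its truncations. Put
$\KA_*(B)=K_*(\cA(G,B))$, using real $K$-theory if $B$ is real.

\begin{lemma}\label{lem:formal}
On $G$-$C^*$-algebras $\KA_*$ has the following properties.
\begin{enumerate}[(i)]
\item It is homotopy invariant, takes extensions to long exact sequences, and
commutes with closures of increasing unions.
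\item It is stable under tensoring with $\cK(\cH)$, for any $G$-Hilbert space
$\cH\ne0$.
\item If $B=\bigoplus_{\omega\in\Omega}B_\omega$ is graded by a $G$-set with
finite stabilizers, then $\KA_*(B)\to K_*(B\rtimes_rG)$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functor $\cA(G,-)$ preserves homotopies and isometric inclusions. It is
exact because coefficients can be lifted with almost the same norm.

(ii) Let $U$ be the representation on $\cH$. The map
$(T\otimes b)g\mapsto(TU_g\otimes b)g$ is an isometric isomorphism onto the
algebra defined by the trivial action on $\cK(\cH)$. The latter is the closure of
an increasing union of matrix algebras over $\cA(G,B)$.

(iii) The corner defined by a finite subset of $\Omega$ involves only finitely
many group elements, so it is the same in both completions. These corners have
dense union in both.
\end{proof}

By the universal property of Kasparov theory~\cite{Me,MN}, the functor $\KA_*$
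factors through $KK^G$, compatibly with the map to $K_*(-\rtimes_rG)$.
Equivariant asymptotic morphisms act on it as well, in a homotopy invariant way.
Indeed, such a morphism is a homomorphism to
$C_b([1,\infty),B)/C_0([1,\infty),B)$, and the ideal is contractible.

A separable $G$-$C^*$-algebra is \emph{weakly contractible} if it is zero in
$KK^H$ for every finite subgroup $H$.

\begin{theorem}\label{thm:vanishing}
If $N$ is a weakly contractible real or complex $G$-$C^*$-algebra, then
$\KA_*(N)=0$.
\end{theorem}

\subsection{Vanishing of the Euler class}

Let $\cS=C_0(\IR)$, graded by even and odd functions. Let
$\cQ=\cS\mathbin{\widehat\otimes}\Cl$ and let $\iota\colon\cS\to\cQ$ be the
inclusion. After forming $\cQ$ we forget the gradings.

We use the following concrete model. Let $\Cl'$ be obtained from $\Cl$ by adding
one $G$-invariant Clifford generator $e_0$. Put
\[
\overline\cQ=\{f\in C([0,\pi/2],\Cl')\mid f(0)\in\Cl\}.
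\]
Then $\cQ$ is the ideal of functions vanishing at $\pi/2$, and
$\iota(f)(t)=f(e_0\tan t)$.

\begin{proposition}\label{prop:Euler}
For every complex $G$-$C^*$-algebra $N$, the map
$\iota_*\colon\KA_0(\cS\otimes N)\to\KA_0(\cQ\otimes N)$ is zero.
\end{proposition}

\begin{proof}
\emph{Step 1: representatives.} Two idempotents that are congruent modulo a
closed ideal define a class in $K_0$ of the ideal. This class is invariant under
homotopies of such pairs. Given a grading $\theta$ and an involution $F$ that
anticommutes with $\theta e_0\sin t$, we obtain an idempotent
\[
P(F)=\tfrac12(1+F\cos t+\theta e_0\sin t).
\]

The boundary map $\KA_1(N)\to\KA_0(\cS\otimes N)$ of the cone extension is
bijective. After replacing $N$ by a matrix algebra over $N$, a given class
therefore comes from an invertible element $u=1+a$ with $a\in\cA(G,N)$ finitely
supported. By the usual formula for the boundary map it is, up to sign, the class
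of the pair $(P(F_u),P(F_1))$. Here
$F_u=\bigl(\begin{smallmatrix}0&u^{-1}\\u&0\end{smallmatrix}\bigr)$ and
$\theta=\operatorname{diag}(1,-1)$. Let $\kappa\in\KA_0(\cQ\otimes N)$ be the
image of the class of this pair.

Choose a finitely supported $b$ such that $a+b+ab$ and $a+b+ba$ have norm less
than $1/(2C_1)$. Choose $S$ to contain the supports of $a$ and $b$ and their
products. Apply Proposition~\ref{prop:transfer} to the subgroup generated by $S$,
with $\varepsilon$ to be fixed in Step~4.

Put $A=\overline\cQ\otimes N^+$, where $N^+$ is the unitization. For a
$G$-$C^*$-subalgebra $A'\subset A$ let $\mathfrak L(A')$ be the closure of the
span of the operators $Y\otimes a'$ on $\cE\check\otimes A$. Here $Y$ is bounded
and $a'\in A'$ acts by left multiplication. Let $\mathfrak K(A')$ be the ideal
obtained by taking $Y$ of finite rank. The group acts isometrically on these
algebras through its action on $A$.

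The finite rank operators form a directed union of matrix algebras, each of which
contains $\Pi$ as a rank one idempotent. So $\Pi\otimes-$ induces an isomorphism
$\KA_*(A')\cong\KA_*(\mathfrak K(A'))$.

From now on $\theta=\operatorname{diag}(\gamma,-\gamma)$. We consider involutions
in $M_2(\cA(G,\mathfrak L(\Cl\otimes N^+)))$ that anticommute with
$\theta e_0\sin t$. We write $F\equiv F'$ if $F-F'$ has coefficients in
$\mathfrak K(\Cl\otimes N)$. In that case the pair $(P(F),P(F'))$ defines a class
$\langle F,F'\rangle\in\KA_0(\cQ\otimes N)$.

\emph{Step 2: mapping cones.} Let $f\in1+\cA(G,\mathfrak K(N))$ be even and
commute with $d$. Put
\[
\partial_f=\begin{pmatrix}d&0\\f&-d\end{pmatrix},\qquad
\Gamma_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad F_0=\partial_1+\Gamma_1.
\]
A \emph{contraction} for $f$ is a $\theta$-odd matrix $\Gamma\equiv\Gamma_1$ over
$\cA(G,\mathfrak L(N^+))$ with $\partial_f\Gamma+\Gamma\partial_f=1$. Then
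$\Gamma^2$ commutes with $\partial_f$, so $\Gamma\partial_f\Gamma$ is a
contraction of square zero. Hence $F=\partial_f+\Gamma\partial_f\Gamma$ is an odd
involution with $F\equiv F_0$.

Contractions form a convex set, so $\tau(f)=\langle F,F_0\rangle$ depends only on
$f$. Let $k\in\cA(G,\mathfrak K(N))$ be odd. Conjugation by
$\bigl(\begin{smallmatrix}1&0\\sk&1\end{smallmatrix}\bigr)$ for $s\in[0,1]$ shows
that $f+dk+kd$ has a contraction if $f$ has one, and that
$\tau(f+dk+kd)=\tau(f)$.

The element $f_0=1+\Pi\otimes a$ is invertible and has the contraction
$\bigl(\begin{smallmatrix}0&f_0^{-1}\\0&0\end{smallmatrix}\bigr)$. The resulting
involution is $F_u$ on the image of $\Pi$ and agrees with $F_0$ on the kernel.
Thus $\tau(f_0)=\kappa$.

\emph{Step 3: the transfer of $u$.} For $x=\sum_{g\in S}x_gg$ with $x_g\in N$ put
$\widetilde x=\sum_g(T_g\otimes x_g)g$. Monotonicity of the norm gives
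$\|\widetilde x\|\le C_1\|x\|$. This step has no analogue for the reduced
$C^*$-norm.

Put $f=1+\widetilde a$ and $f'=1+\widetilde b$. By
Proposition~\ref{prop:transfer}~(iii) and Step~2 we have $\tau(f)=\kappa$. By
part~(ii) of that proposition
\[
f'f=1+w_1+dh_1+h_1d,\qquad ff'=1+w_2+dh_2+h_2d.
\]
Here $w_1=(a+b+ba)^\sim$ and
$h_1=\sum_{g,h}(H_{g,h}\otimes b_g\,g(a_h))\,gh$, and $w_2,h_2$ are obtained by
exchanging $a$ and $b$. Note that $\|w_i\|\le1/2$.

The anticommutator of $\partial_f$ with
$\bigl(\begin{smallmatrix}-h_1&f'\\0&h_2\end{smallmatrix}\bigr)$ is
\[
\Theta=\begin{pmatrix}1+w_1&0\\h_2f-fh_1&1+w_2\end{pmatrix}.
\]
It is invertible and commutes with $\partial_f$. Therefore
$\Gamma=\bigl(\begin{smallmatrix}-h_1&f'\\0&h_2\end{smallmatrix}\bigr)\Theta^{-1}$
is a contraction for $f$. Let $F$ be the associated involution.

\emph{Step 4: the null-homotopy.} The entries of $F$ and $F_0$ are fixed
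polynomials in $d$, $f$, $f'$, $h_i$ and $(1+w_i)^{-1}$. The norms of these
elements are bounded in terms of $a$ and $b$ alone. By
Proposition~\ref{prop:transfer}~(iv) their commutators with $\bc$ have norm at
most $\varepsilon$ times such a bound. So we can fix $\varepsilon$ such that
$F\bc-\bc F$ and $F_0\bc-\bc F_0$ have norm less than $1$.

The involution $\theta\bc$ anticommutes with $\theta e_0\sin t$. For
$s\in[0,\pi/2]$ the element $Y_s=F\cos s+\theta\bc\sin s$ satisfies
\[
Y_s^2=1+\theta(\bc F-F\bc)\sin s\cos s.
\]
Define $(Y_s^2)^{-1/2}$ by the binomial series. Then $Y_s(Y_s^2)^{-1/2}$ is a
path of involutions of the type considered in Step~1, from $F$ to $\theta\bc$.
The same formula gives a path from $F_0$ to $\theta\bc$, and the two paths are
congruent. Hence
$\kappa=\langle F,F_0\rangle=\langle\theta\bc,\theta\bc\rangle=0$.
\end{proof}

\subsection{Bott periodicity and assembly}

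We recall what we need from Higson-Kasparov-Trout~\cite{HKT}, see
also~\cite[Sections~4--6]{HK}. Let $\cC$ be the inductive limit of the algebras
$\cS\mathbin{\widehat\otimes}C_0(\IR^E,\Cl(\IR^E))$ over the finite subsets
$E\subset G$, taken along the Bott homomorphisms. It is a nuclear
$G$-$C^*$-algebra. The empty set gives an equivariant homomorphism
$\beta\colon\cS\to\cC$. The periodicity theorem says that \emph{$\beta$ has a
left inverse in equivariant $E$-theory}, given by the Dirac asymptotic morphism.
This holds for every linear isometric action; properness plays no role.

Moreover $\cC$ is a $C_0(\Omega)$-algebra. Here $\Omega=[0,\infty)\times\ell^2$
carries the coarsest topology in which $t^2+\|v\|^2$ and all coordinates $v(g)$
are continuous. Evaluation at the origins of the spaces $\IR^E$ gives an
equivariant surjection $\cC\to\cQ$, whose composite with $\beta$ is $\iota$. Its
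kernel $\cP$ is the ideal belonging to the open set $\{v\ne0\}$.

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $N$ be complex. We first show $\KA_*(\cP\otimes N)=0$. The set $\{v\ne0\}$ is
the increasing union of the open sets
\[
\Omega_r=\{(t,v)\mid t^2+\|v\|^2<r^2,\ \max_g|v(g)|>1/r\}.
\]
On $\Omega_r$ the cardinality of $E(v)=\{g\mid|v(g)|>1/r\}$ is bounded and lower
semicontinuous. On each of its level sets, $v\mapsto E(v)$ is a locally constant
equivariant map to the set of non-empty finite subsets of $G$. That $G$-set has
finite stabilizers.

So the ideal belonging to $\Omega_r$ has a finite filtration whose subquotients
$B$ are as in Lemma~\ref{lem:formal}~(iii). By Green's imprimitivity theorem
$\KA_*(B\otimes N)$ is a sum of groups $K_*((B_\omega\otimes N)\rtimes H)$ with
$H$ finite. These vanish since $N$ is weakly contractible. All algebras with
which we tensor $N$ are nuclear, so the extensions remain exact. The claim
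follows from Lemma~\ref{lem:formal}~(i).

Consequently both maps in
\[
\KA_0(\cS\otimes N)\xrightarrow{\ \beta_*\ }\KA_0(\cC\otimes N)
\longrightarrow\KA_0(\cQ\otimes N)
\]
are injective. Their composite is zero by Proposition~\ref{prop:Euler}. Thus
$\KA_1(N)=0$. Replacing $N$ by its suspension gives $\KA_0(N)=0$.

If $N$ is real, its complexification is weakly contractible. Karoubi's descent
theorem~\cite{Ka} says that the real $K$-groups of a real Banach algebra all
vanish if the $K$-groups of its complexification do. We apply this to
$\cA(G,N)$.
\end{proof}

Let $Y$ be a proper cocompact $G$-space. Choose $c\ge0$ in $C_c(Y)$ with
$\sum_gg(c)^2=1$. The finite sum $p_Y=\sum_gc\,g(c)\,g$ is an idempotent in
$\cA(G,C_0(Y))$. Sending $z\in KKO^G_*(C_0(Y),B)$ to $z_*[p_Y]$ defines a
homomorphism
\[
\mu_B\colon KO_*^G(\EG;B)\to\KA_*(B).
\]
It is natural for $KKO^G$-morphisms in $B$. Its composite with the map to
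$KO_*(B\rtimes_rG)$ is the Baum-Connes assembly map.

\begin{corollary}\label{cor:assembly}
The map $\mu_\IR\colon KO_*^G(\EG)\to\KA_*(\IR)$ is bijective.
\end{corollary}

\begin{proof}
We use the following results of Meyer-Nest~\cite{MN}, which are valid for real
algebras. There is a morphism $\mathsf P\to\IR$ in $KKO^G$ whose cone is weakly
contractible, where $\mathsf P$ lies in the localizing subcategory generated by
the algebras induced from finite subgroups. It induces an isomorphism on
$KO^G_*(\EG;-)$. The Baum-Connes assembly map with coefficients $\mathsf P$ is
bijective.

By Lemma~\ref{lem:formal} the map
$\KA_*(\mathsf P)\to KO_*(\mathsf P\rtimes_rG)$ is bijective. Hence
$\mu_{\mathsf P}$ is bijective. By Theorem~\ref{thm:vanishing} so is
$\KA_*(\mathsf P)\to\KA_*(\IR)$. The claim follows by naturality.
\end{proof}

\section{The Dirac operator}\label{sec:Dirac}

Let $G$ and $X$ be as in Definition~\ref{def:class}, with $n$ divisible by $8$.
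Let $D$ be the Dirac operator on the real Hilbert space
$\cH=\cH^+\oplus\cH^-$ of spinors. Assume that $L=\Delta+\scal/4$ satisfies
$L\ge\lambda_0>0$ on $L^2(X)$, and let $k_t$ be the heat kernel of $L$.

The Lichnerowicz formula and Kato's inequality~\cite{HSU} give the pointwise
estimate
\begin{equation}\label{eq:Kato}
|e^{-tD^2}(x,y)|\le k_t(x,y).
\end{equation}
In particular $D^2\ge\lambda_0$. So $W=D|D|^{-1}$ is an odd involution. It
commutes with $G$, and it commutes with $C_0(X)$ modulo compact operators.

Let $G$ act on $\mathcal B(\cH)$ by conjugation, and choose $c$ as above for
$Y=X$. For a bounded operator $T$ commuting with $G$ consider the formal sum
\[
T^\sharp=\sum_g\bigl(c\,T\,g(c)\bigr)\,g.
\]
Then $1^\sharp=p_X$. If $T_1^\sharp$ and $T_2^\sharp$ belong to
$\cA(G,\mathcal B(\cH))$, then $T_1^\sharp T_2^\sharp=(T_1T_2)^\sharp$, because
$\sum_gg(c)^2=1$.

\begin{lemma}\label{lem:W}
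The sum $W^\sharp$ belongs to $\cA(G,\mathcal B(\cH))$.
\end{lemma}

\begin{proof}
Put $K=\supp c$. The number of $g$ with $\operatorname{dist}(K,gK)\le r$ grows at
most exponentially in $r$. By unit propagation speed~\cite{CGT}, for $r=
\operatorname{dist}(K,gK)>0$ the norm of $c\,f(D)\,g(c)$ is at most a constant
times $\int_{|s|\ge r}|\widehat f(s)|\,ds$. So the coefficients of $f(D)^\sharp$
are absolutely summable if $f$ is bounded and $\widehat f$ has Gaussian decay.
This applies to the functions $xe^{-x^2}$, to $e^{-tx^2}$ locally uniformly in
$t>0$, and to the error function
$\chi(x)=\pi^{-1/2}\int_0^2xe^{-tx^2}t^{-1/2}\,dt$. We have
\[
W=\chi(D)+\frac1{\sqrt\pi}\int_2^\infty De^{-D^2}\,e^{-(t-1)D^2}\,\frac{dt}{\sqrt t}.
\]
It therefore suffices to show that $\|(e^{-tD^2})^\sharp\|$ decays exponentially
as $t\to\infty$.

Put $h(z)=\sup_{x\in K}k_{1/2}(x,z)$. This function has Gaussian decay, since $X$
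has bounded geometry. So $\sum_g\langle h,gh\rangle<\infty$, and
$\delta_g\mapsto gh$ defines a bounded operator $R\colon\ell^2\to L^2(X)$. For
$t\ge1$ the estimate~\eqref{eq:Kato} and the semigroup property give
\[
\|c\,e^{-tD^2}g(c)\|\le\|c\|_{L^2}^2\sup_{x,y\in K}k_t(x,gy)
\le\|c\|_{L^2}^2\,\phi_t(g),\qquad
\phi_t(g)=\langle h,e^{-(t-1)L}gh\rangle.
\]
The matrix $(\phi_t(g^{-1}g'))_{g,g'}$ is that of $R^*e^{-(t-1)L}R$. Hence
convolution by $\phi_t$ has norm at most $\|R\|^2e^{-(t-1)\lambda_0}$.
\end{proof}

\begin{proposition}\label{prop:index}
We have $\mu_\IR[X]=0$.
\end{proposition}

\begin{proof}
The Dirac class is represented by the quasihomomorphism that sends
$f\in C_0(X)$ to the pair $(f,WfW)$ of operators on $\cH^+$. Write $p=p_X$. Under
the stability isomorphism, $\mu_\IR[X]$ is thus the class of the pair of
idempotents $(p,WpW)$ in $\cA(G,\mathcal B(\cH^+))$, relative to the ideal
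$\cA(G,\cK(\cH^+))$.

Let $v$ and $v'$ be the restrictions to $\cH^+$ of the even elements $WW^\sharp$
and $W^\sharp W$. They belong to $\cA(G,\mathcal B(\cH^+))$ by
Lemma~\ref{lem:W}. Since $(W^\sharp)^2=p$, we have $v'v=p$ and $vv'=WpW$. All
coefficients of $v-p$ and $v'-p$ are compact, so these elements lie in the ideal.

In the algebra of pairs congruent modulo the ideal, $(p,v)$ and $(p,v')$
therefore give an equivalence between the idempotents $(p,p)$ and $(p,WpW)$. So
the class vanishes.
\end{proof}

\section{Proof of the General Theorem and its consequences}\label{sec:proofs}

\begin{proof}[Proof of the General Theorem]
If $n$ is divisible by $8$, combine Proposition~\ref{prop:index} with
Corollary~\ref{cor:assembly}.

In general replace $X$ by $X\times\IR^k$ and $G$ by $G\times\IZ^k$, where $n+k$
is divisible by $8$. This does not change the bottom of the spectrum. It replaces
$[X]$ by its product with the class of the torus $T^k$. Multiplication by this
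class is injective, because
\[
KO^{G\times\IZ}_*(\EG\times\IR)\cong KO^G_*(\EG\times S^1)\cong
KO^G_*(\EG)\oplus KO^G_{*-1}(\EG),
\]
and the product with $[S^1]$ has the identity as its second component.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (i) is the General Theorem for $X=\widetilde M$.

For (ii), multiplication by $[\IB]$ is the periodicity isomorphism of
$KO$-homology. So (i), applied to $M\times\IB^k$, gives one implication.

For the converse let $T_*(BG)\subset\Omega_*^{\mathrm{spin}}(BG)$ be the subgroup
represented by total spaces of $\mathbb HP^2$-bundles with structure group
$PSp(3)$, mapped to $BG$ through the base. These manifolds have positive scalar
curvature. By Kreck-Stolz~\cite[Theorem~C]{KS} the spin orientation induces an
isomorphism
\[
\bigl(\Omega_*^{\mathrm{spin}}(BG)/T_*(BG)\bigr)[\IB^{-1}]\cong KO_*(BG).
\]
So if $[M]=0$, the bordism class of $M\times\IB^k$ lies in $T_*(BG)$ for some
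$k\ge1$. The bordism theorem says that a connected closed spin manifold of
dimension at least $5$ with fundamental group $G$ has a metric of positive scalar
curvature as soon as its class in $\Omega_*^{\mathrm{spin}}(BG)$ has a
representative with such a metric, see~\cite{RS}. We apply it to
$M\times\IB^k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
For any group $G$ the map $KO_n(BG)\to KO_n^G(\EG)$ is rationally
injective~\cite[Section~7]{BCH}. The higher $\widehat A$-genera are the components
of the Pontryagin character of the class in $KO_n(BG)$. Apply the Main Theorem to
each component of a manifold of positive scalar curvature, with its own
fundamental group. It follows that its higher $\widehat A$-genera vanish.

Conversely, $\Omega_*^{\mathrm{spin}}(BG)\otimes\IQ$ is a free module over
$\Omega_*^{\mathrm{spin}}\otimes\IQ=\IQ[K3,\mathbb HP^2,\mathbb HP^3,\dots]$, on
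generators lifting a basis of $H_*(BG;\IQ)$. The higher $\widehat A$-genera
vanish precisely on the submodule generated by the multiples of the
$\mathbb HP^j$. Products with $\mathbb HP^j$ have positive scalar curvature.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aspherical}]
We may assume that $M$ is oriented. The contractible manifold $X=\widetilde M$
has a unique spin structure. The lifts of the deck transformations to it form an
extension $G$ of the torsion free group $\pi_1(M)$ by $\IZ/2$. The space $X$ is a
cocompact model for $\EG$, so $KO^G_n(\EG)=KKO_n^G(C_0(X),\IR)$.

Forget the action and restrict to an open ball in $X$. Then $[X]$ becomes a
generator of $KKO_n(C_0(\IR^n),\IR)\cong\IZ$. Hence $[X]\ne0$, and the General
Theorem gives the claim.
\end{proof}

\end{document}
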